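# The spectral halo on the partially ordinary part of the Siegel eigenvariety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be an odd prime. We prove the halo conjecture for those components of the eigenvariety of $\mathrm{GSp}_{2g}$ that are ordinary for a parabolic subgroup of semisimple rank one. For $\mathrm{GSp}_4$, these are the Siegel-ordinary and the Klingen-ordinary components. Over a boundary annulus they break into pieces that are finite over weight space. Closer to the boundary, their slopes, counted by Euler characteristic, form finitely many arithmetic progressions. We need no hypothesis on residual Galois representations or on the vanishing of cohomology. The main step identifies the leading term of $U_p$ with a Hermite interpolation map.

## 1. Introduction

### 1.1. Background

Let $\kappa$ be a $p$-adic character of $\mathbf Z_p^\times$ and put $w=\kappa(\exp p)-1$. The halo conjecture of Coleman–Mazur and Buzzard–Kilford describes the eigencurve where $|w|$ is close to $1$. The basic result is the following.

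**Theorem 1.1.1** (Liu–Wan–Xiao [LWX]). *Over the region $0<v(w)<1$, the spectral curve of a definite quaternion algebra over $\mathbf Q$ split at $p$ is a disjoint union of finite flat covers. Over a smaller annulus, the numbers $v(U_p)/v(w)$ depend only on the connected component of weight space, and they form finitely many arithmetic progressions.*

This theorem has been developed in several directions.

- Diao–Yao [DY] treat the Coleman–Mazur eigencurve itself, and Ren–Zhao [RZ] treat Hilbert modular forms at a totally split prime.
- Liu–Truong–Xiao–Zhao [LTXZ] study slopes for abstract $\mathrm{GL}_2(\mathbf Q_p)$-modules that are projective over the Iwasawa algebra.
- For general groups, Johansson–Newton [JN] extend eigenvarieties to the boundary. For definite unitary groups, Ye [Ye] bounds the Newton polygon from both sides, but the two bounds do not meet.

Diao–Rosso–Wu [DRW] interpolate the Eichler–Shimura decomposition for $\mathrm{GSp}_4$ near points of small slope, and they name a Siegel halo theorem among the applications they hope for. We take up that question here, by a different method.

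### 1.2. Main results

Let $G=\mathrm{GSp}_{2g}$, defined by an antidiagonal form. Let $B=TN$ be the upper triangular Borel subgroup and let $\mathrm{Iw}\subset G(\mathbf Z_p)$ be the corresponding Iwahori subgroup. Write $\mathrm{Sh}$ for the Siegel modular variety of level $K^p\,\mathrm{Iw}$, where $K^p$ is neat.

Let $\alpha_1,\dots,\alpha_g$ be the simple roots. The elements
$$t_i=\mathrm{diag}(p^2\mathbf 1_i,\ p\mathbf 1_{2g-2i},\ \mathbf 1_i)\quad(i<g),\qquad t_g=\mathrm{diag}(p\mathbf 1_g,\ \mathbf 1_g)$$
satisfy $v(\alpha_j(t_i))=\delta_{ij}$. Let $U_i$ be the corresponding Hecke operators, in the usual integral normalisation, and put $U=U_1\cdots U_g$.

Let $\mathcal W$ be the rigid space of characters of $T(\mathbf Z_p)$. Its connected components $\mathcal W_\omega$ are indexed by the characters $\omega$ of $T(\mathbf F_p)$. Let $D_\kappa$ be the Ash–Stevens module of distributions of weight $\kappa$. We denote by $\mathcal E$ the reduced union of the $(g+1)$-dimensional components of the eigenvariety attached to $H^*(\mathrm{Sh},D_\kappa)$ in [Han]. For $g=2$ it contains the eigenvariety of [DRW], with one more variable accounting for twists.

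Fix a simple root $\alpha=\alpha_i$. Let $P=LN_P$ be the standard parabolic subgroup whose Levi factor has roots $\pm\alpha$, so that $L\cong\mathrm{GL}_2\times\mathbb G_m^{g-1}$. Put
$$U_P=\prod_{j\ne i}U_j,\qquad \mathcal E^\alpha=\{x\in\mathcal E:\ v(U_P(x))=0\}.$$
Then $\mathcal E^\alpha$ is a union of connected components of $\mathcal E$. For $g=2$ it is the Siegel-ordinary locus when $\alpha$ is short and the Klingen-ordinary locus when $\alpha$ is long. For $g=1$ it is all of $\mathcal E$.

Finally, put
$$w=\kappa(\alpha^\vee(\exp p))-1,\qquad \mathcal W^\alpha=\{\kappa:\ 0<v(w)<1\},\qquad \mathrm{sl}=\frac{v(U)}{(p-1)\,v(w)}.$$
The other $g$ weight variables are unrestricted on $\mathcal W^\alpha$.

**Theorem 1.2.1.** *There is a decomposition into open and closed subspaces*
$$\mathcal E^\alpha|_{\mathcal W^\alpha}=\mathcal E_{\{0\}}\sqcup\mathcal E_{(0,1)}\sqcup\mathcal E_{\{1\}}\sqcup\mathcal E_{(1,2)}\sqcup\cdots$$
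*such that each $\mathcal E_J$ is finite over $\mathcal W^\alpha$ and $\mathrm{sl}(x)\in J$ for all $x\in\mathcal E_J$. The number of values of $U$ on a fibre of $\mathcal E_J\to\mathcal W^\alpha$ is bounded independently of the fibre and of $J$.*

Let $Z_1$ be the pro-$p$ part of the centre of $L(\mathbf Z_p)$. For rational numbers $0<\eta,\delta\le1$, put
$$\mathcal W^\alpha(\eta,\delta)=\{\kappa:\ 0<v(w)<\delta,\ \ v(\kappa(y)-1)\ge\eta\text{ for all }y\in Z_1\}.$$
Let $H^j(\mathrm{Sh},D_\kappa)^{\alpha,s}$ be the part of the finite-slope cohomology on which $v(U_P)=0$ and $\mathrm{sl}=s$. Put
$$\mu_\kappa(s)=\sum_j(-1)^{j-g(g+1)/2}\dim H^j(\mathrm{Sh},D_\kappa)^{\alpha,s}.$$

**Theorem 1.2.2.** *For every $\eta$ there exist $\delta>0$ and integers $M,c\ge1$ with the following properties.*

1. *Over $\mathcal W^\alpha(\eta,\delta)$, the function $\mathrm{sl}$ is constant on each connected component of $\mathcal E^\alpha$ and takes values in $M^{-1}\mathbf Z$.*
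2. *For $\kappa\in\mathcal W^\alpha(\eta,\delta)\cap\mathcal W_\omega$, the function $\mu_\kappa=\mu_\omega$ depends only on $\omega$ and is supported on $M^{-1}\mathbf Z_{\geq 0}$.*
3. *Let $\bar\alpha$ be the restriction of $\alpha$ to $T(\mathbf F_p)$. Then $\mu_{\omega\bar\alpha}(s+c)=\mu_\omega(s)$ for all $s>0$.*

*In particular, the positive slopes, counted by $\mu_\omega$, form finitely many arithmetic progressions of common difference $(p-1)c$.*

**Corollary 1.2.3.** *Let $\mathcal C$ be an irreducible component of $\mathcal E^\alpha$.*

1. *For every dominant algebraic weight $\lambda$, the component $\mathcal C$ contains classical points of weight $\lambda$, with nebentypus at $p$, at which $v(U)$ is arbitrarily small.*
2. *If $\mathcal C$ is finite over $\mathcal W$, then $v(U)=0$ on $\mathcal C$.*

**Remark 1.2.4.** These results fall short of a halo theorem for the whole Siegel eigenvariety. We prove nothing about components on which two of the $U_j$ have positive slope. Nor do we strengthen the Eichler–Shimura theorem of [DRW].

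**Remark 1.2.5.** The lower bound for the Newton polygon in §3 is that of [LWX], as is the passage to a smaller annulus. The reflection argument in §4.3 follows [LWX] and Bergdall–Pollack [BP]. Embedding an admissible representation of $\mathrm{GL}_2$ into one that is injective over a compact subgroup is an idea of Paškūnas and Emerton–Paškūnas [EP].

We depart from [LWX] in showing that the lower bound is attained. In place of Atkin–Lehner theory for classical forms, we use Hermite interpolation at the points of $\mathbf F_p$. This needs no condition on the square of the Atkin–Lehner operator. It therefore applies to an elementary resolution of any admissible representation, which is why no projectivity or vanishing hypothesis appears.

### 1.3. Outline of the paper

In §2 we construct these resolutions and write $U$ in coordinates. In §3 we determine enough of its Newton polygon to decompose the spectral variety. In §4 we use parabolic Hida theory to deduce the main results.

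### Conventions and notations

- The prime $p$ is odd and $v(p)=1$.
- For a profinite set $X$ and a topological group $A$, we write $C(X,A)$ for the continuous functions $X\to A$.
- A smooth $p$-power torsion module over a compact $p$-adic Lie group $H$ is *admissible* if its Pontryagin dual is finitely generated over $\mathbf Z_p[[H]]$.
- For dominant $\lambda$, we write $V_\lambda$ for the usual lattice in the irreducible representation of $G$ of highest weight $\lambda$, and we put $W_\lambda=V_\lambda^{N_P}$. Weights are normalised so that $D_\lambda$ maps onto $V_\lambda^\vee[1/p]$.

## 2. Modules with an Atkin–Lehner operator

This section and the next are local. Put $K=L(\mathbf Z_p)=\mathrm{GL}_2(\mathbf Z_p)\times(\mathbf Z_p^\times)^{g-1}$ and $I=K\cap\mathrm{Iw}$. In the factor $\mathrm{GL}_2$, consider
$$n_j=\begin{pmatrix}1&j\\0&1\end{pmatrix},\quad n^-_j=\begin{pmatrix}1&0\\j&1\end{pmatrix},\quad \mathsf s=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad \varpi=\begin{pmatrix}0&1\\p&0\end{pmatrix},\quad \tau=\mathsf s\varpi=\begin{pmatrix}p&0\\0&1\end{pmatrix}.$$
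The element $\varpi$ normalises $I$.

### 2.1. Resolutions

**Definition 2.1.1.** A *pair* $(V,\Phi)$ consists of an admissible $K$-module $V$ and an additive automorphism $\Phi$ of $V$ such that
$$\Phi\circ x=(\varpi x\varpi^{-1})\circ\Phi\qquad\text{for all }x\in I.$$
The pair is *cofree* if $V=C(K,\mathbf Q_p/\mathbf Z_p)^r$ for some $r$, with $K$ acting by right translation.

Pairs form an abelian category. Choose representatives $g_a\in\mathrm{GL}_2(\mathbf Z_p)$ for the cosets $a\in K/I=\mathbf P^1(\mathbf F_p)$. They identify $C(K,-)^r$ with $C(I,-)^d$, where $d=r(p+1)$. The formula
$$(\sigma f)(g_ax)=f(g_a\varpi^{-1}x\varpi)\qquad(x\in I)$$
makes $(C(K,\mathbf Q_p/\mathbf Z_p)^r,\sigma)$ a pair. Every other pair structure on this module has the form
$$\Phi=\sigma\gamma,\qquad\gamma\in\mathrm{GL}_d(\mathbf Z_p[[I]]),\tag{1}$$
where $\mathbf Z_p[[I]]$ acts through left translations.

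**Lemma 2.1.2.** *Every pair has a right resolution by cofree pairs.*

*Proof.* It suffices to embed $(V,\Phi)$ in a cofree pair. Choose a $K$-linear embedding $\iota:V\to C=C(K,\mathbf Q_p/\mathbf Z_p)^r$. Then $\iota'=\sigma^{-1}\iota\Phi$ is an $I$-linear embedding. Since $C$ is an injective $I$-module, it has $I$-linear endomorphisms $A$ and $A'$ with $A\iota=\iota'$ and $A'\iota'=\iota$.

Let $\gamma$ be the automorphism of $C\oplus C$ obtained by applying, in this order,
$$(x,y)\mapsto(x,y+Ax),\qquad(x,y)\mapsto(x-A'y,y),\qquad(x,y)\mapsto(y,x).$$
It sends $(\iota x,0)$ to $(\iota'x,0)$. Hence $(\iota,0)$ embeds $(V,\Phi)$ in $(C\oplus C,\sigma\gamma)$. ∎

### 2.2. The operator $U$ on a cofree pair

Fix a cofree pair and write it as in (1). The operators $\sigma$ and $\gamma$ also act on $C(K,R)^r$ for every profinite $\mathbf Z_p$-algebra $R$. Let $\kappa:T(\mathbf Z_p)\to R^\times$ be a continuous character, and put $\chi=\kappa\circ\alpha^\vee$.

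Let $C_\kappa$ be the space of those $f\in C(K,R)^r$ satisfying
$$f(xn_jy)=\kappa(y)f(x)\qquad(j\in\mathbf Z_p,\ y\in T(\mathbf Z_p)).$$
The functions $f_a(z)=f(g_an^-_{pz})$ identify $C_\kappa$ with $C(\mathbf Z_p,R)^d$. On this space define
$$U=\sum_{j=0}^{p-1}n_j\,\mathsf s\,\Phi=\mathsf R\gamma,\qquad\text{where}\quad \mathsf R=\sum_{j=0}^{p-1}n_j\,\mathsf s\,\sigma.$$

If $x\in I\cap\mathrm{GL}_2(\mathbf Z_p)$ has first column $(x_1,px_2)$, then
$$f(g_ax)=\kappa\big(\mathrm{diag}(x_1,\det x/x_1)\big)\,f_a(x_2/x_1).\tag{2}$$
Thus left translation by an element of $I$ has the form
$$\varphi(z)\longmapsto u\,\chi\Big(1+p\tfrac BAz\Big)\,\varphi\Big(\frac{C+Dz}{A+pBz}\Big),\tag{3}$$
where $A,D\in\mathbf Z_p^\times$, $B,C\in\mathbf Z_p$, and $u$ is a value of $\kappa$.

**Lemma 2.2.1.** *We have*
$$(\mathsf Rf)_a(z)=\sum_{b\ne a}u_{ab}\,\chi(1+p\xi_{ab}z)\,f_b\Big(c_{ab}+\frac{p\beta_{ab}z}{1+p\xi_{ab}z}\Big).$$
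*Here $c_{ab},\xi_{ab}\in\mathbf Z_p$ and $\beta_{ab}\in\mathbf Z_p^\times$ are independent of $\kappa$, and $u_{ab}$ is the value of $\kappa$ at a fixed element. Moreover:*

1. *for fixed $b$, the $c_{ab}$ represent all classes modulo $p$;*
2. *for fixed $a$, the $\xi_{ab}$ represent all classes modulo $p$.*

*Proof.* As $j$ varies, $g_an^-_{pz}n_j\mathsf s$ runs through the cosets $b\ne a$, in an order independent of $z$. Write $g_b^{-1}g_a=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$. The entry $C$ is a unit.

The corresponding term of $(\mathsf Rf)_a(z)$ is $f(g_bx)$, where
$$x=\varpi^{-1}g_b^{-1}g_a\,n^-_{pz}\,n_j\,\tau .$$
This matrix has first column $(C+pDz,\ p(A+pBz))$ and determinant $BC-AD$. So (2) gives the formula, with
$$c_{ab}=A/C,\qquad \xi_{ab}=D/C,\qquad \beta_{ab}=(BC-AD)/C^2.$$
Modulo $p$, we have $c_{ab}=g_b^{-1}(a)$ and $\xi_{ab}=-g_a^{-1}(b)$ as points of $\mathbf P^1(\mathbf F_p)\smallsetminus\{\infty\}$. The last two assertions follow. ∎

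### 2.3. Algebraic weights

Let $\lambda$ be dominant. The operator $\tau_W=\lambda(\tau)\tau^{-1}$ preserves $W_\lambda$ and fixes a highest weight vector.

For a pair $(V,\Phi)$, consider the endomorphism $\phi\mapsto\mathsf s\Phi\circ\phi\circ\tau_W$ of $\mathrm{Hom}(W_\lambda,V)$. It intertwines the actions of $I\cap\tau^{-1}I\tau$ and $I\cap\tau I\tau^{-1}$. Composing with restriction and corestriction defines an operator $U$ on $H^a(I,\mathrm{Hom}(W_\lambda,V))$. This is an endomorphism of a $\delta$-functor on pairs. Cofree pairs are acyclic, so it can be computed on a resolution as in Lemma 2.1.2.

For a cofree pair,
$$H^0(I,\mathrm{Hom}(W_\lambda,V))=\mathcal L_\lambda\otimes\mathbf Q_p/\mathbf Z_p,\qquad \mathcal L_\lambda=\mathrm{Hom}_I\big(W_\lambda,C(K,\mathbf Z_p)^r\big).\tag{4}$$
Evaluation at the highest weight vector embeds the finite free module $\mathcal L_\lambda$ in $C_\lambda$, compatibly with $U$. Its image consists of tuples of polynomials of degree at most $\langle\lambda,\alpha^\vee\rangle$. By (3) and Lemma 2.2.1, the space of all such tuples is stable under both $\gamma$ and $\mathsf R$.

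## 3. The Newton polygon over the boundary

We keep a cofree pair. It is convenient to work with $\gamma\mathsf R$, which is conjugate to $U$.

In §3.1 and §3.2, we fix $\kappa\in\mathcal W^\alpha\cap\mathcal W_\omega$ with values in the ring of integers $\mathcal O$ of a finite extension of $\mathbf Q_p$. Let $\mathfrak m$ be the maximal ideal and $\mathbf F$ the residue field. Since $0<v(w)<1$ and $p>2$, we have
$$p\in w\mathfrak m,\qquad w^{p-1}\in w\mathfrak m.\tag{5}$$

### 3.1. Mahler expansions

Put $e_m=w^m\binom zm$ and
$$\mathcal A=\Big\{\sum_{m\ge0}b_me_m:\ b_m\in\mathcal O\Big\}\subset C(\mathbf Z_p,\mathcal O).$$
This is a closed subring. It contains $w^mF$ for every integer-valued polynomial $F$ of degree at most $m$.

Reducing the $b_m$ gives a continuous ring homomorphism onto $\overline{\mathcal A}=\prod_m\mathbf Fe_m$, in which $e_me_n=\binom{m+n}me_{m+n}$. We identify $\overline{\mathcal A}$ with the dual of $\mathbf F[y]$ by $\langle e_m,y^n\rangle=\delta_{mn}$. For $\xi\in\mathbf F$, put $\mathrm{ev}_\xi=\sum_m\xi^me_m$. Then
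$$\sum_m\langle \mathrm{ev}_\xi\, e_m,F\rangle\,Y^m=F(\xi+Y)\qquad(F\in\mathbf F[y]).\tag{6}$$

**Lemma 3.1.1.** *Let $h=\sum_{i\ge0}a_iz^i$, where $a_0\in\mathbf Z_p$ and $ia_i\in p^{i-1}\mathbf Z_p$ for $i\ge1$. Then $e_m\circ h$ and $(1+w)^h$ lie in $\mathcal A$. Their reductions are $a_1^me_m$ and $\mathrm{ev}_{a_1}$ respectively.*

*Proof.* We first show that $v(i)\le i-j+v(j!)$ for $1\le j\le i$. This is clear if $j=i$ or $i-j\ge v(i)$. Otherwise put $a=v(i)$. Then $j>p^a-a\ge p^{a-1}$, so $v(j!)\ge a-1$, which suffices.

For $j\ge1$, the $j$-th Mahler coefficient $h_j$ of $h$ is $j!$ times an integral combination of the $a_i$ with $i\ge j$. Hence $h_j\in p^{j-1}\mathbf Z_p$. Moreover $h_1=\sum_{i\ge1}a_i\equiv a_1\pmod p$.

Put $\eta_j=(1+wY)^{h_j}-1$. Then
$$\sum_m(e_m\circ h)Y^m=(1+wY)^h=\prod_{j\ge0}\ \sum_{l\ge0}\eta_j^{\,l}\binom{\binom zj}l.$$
By (5), we have $(1+\eta)^p-1\in\eta\, w\mathfrak m[[Y]]$ for every $\eta\in wY\mathcal O[[Y]]$. It follows that $\eta_j\in w^j\mathfrak m^{j-1}Y\mathcal O[[Y]]$ for $j\ge1$.

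The polynomial $\binom{\binom zj}l$ is integer-valued of degree $jl$, so every factor of the product lies in $\mathcal A[[Y]]$. The factors with $j\ne1$ reduce to $1$, and the factor with $j=1$ reduces to $\sum_la_1^le_lY^l$. This proves the assertion for $e_m\circ h$. Summing over $m$ proves it for $(1+w)^h$. ∎

The lemma applies to the fractional linear function in (3) and to $\beta z/(1+p\xi z)$. It also applies to $h=p^{-1}\log(1+p\xi z)$, for which $(1+w)^h=\chi(1+p\xi z)$.

### 3.2. The leading term of $U$

We write matrices in the Mahler basis $\binom zm$, so that the entry in position $(m,n)$ is a $d\times d$ block. Let $\mathcal P_m\subset\mathbf F[y]^d$ be the space of tuples of degree at most $m$.

**Lemma 3.2.1.** *The matrix of $\gamma$ is $(w^{m-n}\tilde\gamma_{m,n})$, with $\tilde\gamma$ integral. The transpose of the reduction of $\tilde\gamma$ is an endomorphism $\gamma^*$ of $\mathbf F[y]^d$ that depends only on $\omega$. It restricts to an automorphism of each $\mathcal P_m$, and*
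$$\gamma^*\big(y^{kp}\,\mathbf F^d\big)\subset y^{kp}\,\mathbf F^d+\mathcal P_{kp-p}\qquad(k\ge0).$$

*Proof.* By Lemma 3.1.1, the operator (3) preserves $\mathcal A$. By (6), the transpose of its reduction has the form $F(y)\mapsto\bar uF(\beta y+\xi)$ with $\bar u,\beta,\xi\in\mathbf F_p$. These constants depend only on $\omega$ and on the element of $I$, and they are locally constant in the latter.

Hence the entries of $\gamma^*$ are linear combinations of affine substitutions. Such a substitution does not increase degrees, and it takes $y^{kp}$ to a polynomial in $y^p$. Applying the same argument to $\gamma^{-1}$ gives the invertibility. ∎

**Lemma 3.2.2.** *The matrix of $\mathsf R$ is $(w^{m-\lfloor n/p\rfloor}\tilde{\mathsf R}_{m,n})$, with $\tilde{\mathsf R}$ integral. Label the column $n=n_0+pn_1$, where $0\le n_0<p$, by the monomial $x^{n_0}Y^{n_1}$. Then the transpose of the reduction of $\tilde{\mathsf R}$ is*
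$$\mathsf R^*:\mathbf F[y]^d\to\big((\mathbf F[x]/x^p)[[Y]]\big)^d,\qquad(\mathsf R^*F)_b=\sum_{a\ne b}\bar u_{ab}\,(1+x)^{c_{ab}}\,F_a(\xi_{ab}+\beta_{ab}Y).$$

*Proof.* Consider the subring
$$\mathcal B=\prod_{n\ge0}\mathcal O\cdot x^nw^{-\lfloor n/p\rfloor}\ \subset\ \mathcal O[1/p][[x]].$$
With $Y=x^p/w$, we have $\mathcal B/\mathfrak m\mathcal B=(\mathbf F[x]/x^p)[[Y]]$. By (5), the element $Y'=((1+x)^p-1)/w$ lies in $\mathcal B$ and reduces to $Y$.

Take one summand in Lemma 2.2.1, omit its indices, and put $h=\beta z/(1+p\xi z)$. This summand sends the generating series $\sum_n\binom znx^n=(1+x)^z$ to
$$u\,\chi(1+p\xi z)\,(1+x)^c\sum_m(e_m\circ h)\,Y'^m.$$
By Lemma 3.1.1, the coefficient of each $x^nw^{-\lfloor n/p\rfloor}$ lies in $\mathcal A$. The series reduces to
$$\bar u\,(1+x)^c\,\mathrm{ev}_\xi\sum_m\beta^me_mY^m.$$
Now pair with $F_a$ and use (6). ∎

**Lemma 3.2.3** (Hermite interpolation). *Let $k\ge0$. Modulo $Y^k$, the map $\mathsf R^*$ kills $(y^p-y)^k\,\mathbf F^d$ and induces an isomorphism*
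$$\mathcal P_{kp-1}\xrightarrow{\ \sim\ }\big(\mathbf F[x,Y]/(x^p,Y^k)\big)^d.$$

*Proof.* The elements $(1+x)^c$, for $c\in\mathbf F_p$, form a basis of $\mathbf F[x]/x^p$. By the first assertion of Lemma 2.2.1, we therefore have $\mathsf R^*F\equiv0\pmod{Y^k}$ exactly when $F_a$ vanishes to order at least $k$ at $\xi_{ab}$ for all $a\ne b$. By the second assertion, this means that $(y^p-y)^k$ divides every $F_a$. So the displayed map is injective. Both sides have dimension $dkp$. ∎

By Lemmas 3.2.1 and 3.2.2, the matrix of $\gamma\mathsf R$ is
$$\big(w^{m-\lfloor n/p\rfloor}\tilde U_{m,n}\big),\qquad\tilde U=\tilde\gamma\,\tilde{\mathsf R}.\tag{7}$$
The matrix $\tilde U$ is integral, and its reduction $\bar U$ depends only on $\omega$. The rows of $\bar U$ of level $m$ list the coefficients of $\mathsf R^*\gamma^*(y^m\mathbf e)$, as $\mathbf e$ runs through the standard basis of $\mathbf F^d$.

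### 3.3. The Fredholm series

Let $\Lambda=\mathbf Z_p[[T(\mathbf Z_p)]]$. Since $p$ is odd, its factor at $\omega$ is $\mathbf Z_p[[Z_1]][[w]]$. For the universal character, the matrix of $\gamma\mathsf R$ has entries in $\Lambda$.

Put $\ell(m)=m-\lfloor m/p\rfloor$. For a finite set $S$ of row indices, let $\ell(S)$ be the sum of $\ell$ over their levels. Let $H(n)$ be the minimum of $\ell(S)$ over all $S$ with $n$ elements. It grows quadratically in $n$.

By (7), the principal minor on $S$ equals $w^{\ell(S)}\det\tilde U_S$ at each point of $\mathcal W^\alpha$. Taking Gauss norms as $v(w)\to1$ shows that this minor lies in $(p,w)^{\ell(S)}$. The sums of principal minors therefore converge and define a Fredholm series
$$P(\kappa,X)=\sum_nc_n(\kappa)X^n,\qquad c_n\in(p,w)^{H(n)}\subset\Lambda.\tag{8}$$

**Lemma 3.3.1.** *For dominant $\lambda$, the polynomial $\det(1-XU\mid\mathcal L_\lambda)$ divides $P(\lambda,X)$.*

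*Proof.* By §2.3, the matrix of $\gamma\mathsf R$ in weight $\lambda$ is block triangular, with a finite block given by the polynomials of degree at most $\langle\lambda,\alpha^\vee\rangle$. On that block $\gamma\mathsf R$ is conjugate to $U$, and $\mathcal L_\lambda$ is a $U$-stable submodule. ∎

The *slopes* at $\kappa$ are the valuations of the inverse roots of $P(\kappa,X)$.

**Proposition 3.3.2.** *For every $\omega$ and every $k\ge0$, there are integers $n_k^\pm$ with*
$$dkp-d\le n_k^-\le dkp\le n_k^+\le dkp+d$$
*such that the following holds at every $\kappa\in\mathcal W^\alpha\cap\mathcal W_\omega$. Exactly $n_k^-$ slopes are less than $k(p-1)v(w)$, and exactly $n_k^+$ are at most $k(p-1)v(w)$. Moreover, the Newton polygon passes through $(dkp,\ H(dkp)\,v(w))$.*

*Proof.* **Step 1: The dominant minors.** We have $\ell(m)<k(p-1)$ exactly when $m\le kp-2$. We have $\ell(m)=k(p-1)$ exactly when $m\in\{kp-1,kp\}$.

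Let $S_0$ be the set of all indices of level at most $kp-2$. The series
$$w^{\,k(p-1)|S_0|-\ell(S_0)}\,P\big(\kappa,\,w^{-k(p-1)}X\big)\tag{9}$$
is then integral, and it reduces to
$$Q_k(X)=\sum_{S_1,S_2}(-X)^{|S_0|+|S_1|+|S_2|}\det\bar U_{S_0\cup S_1\cup S_2}.$$
Here $S_1$ and $S_2$ run over the sets of indices of level $kp-1$ and of level $kp$ respectively. This polynomial depends only on $\omega$.

**Step 2: Factorisation.** The polynomial $y^{kp}-(y^p-y)^k$ has degree at most $kp-2$. By Lemma 3.2.1, for each $\mathbf e\in\mathbf F^d$ we therefore have
$$\gamma^*(y^{kp}\mathbf e)\in(y^p-y)^k\,\mathbf F^d+\gamma^*\mathcal P_{kp-2}.$$
By Lemma 3.2.3, we can subtract combinations of the rows in $S_0$ from the rows of level $kp$ so that the latter vanish in all columns of level less than $kp$. Let $Z$ be the resulting block in position $(kp,kp)$.

These operations change none of the minors occurring in $Q_k$, and they make each of them block triangular. Hence
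$$Q_k(X)=\det(1-XZ)\cdot\sum_{S_1}(-X)^{|S_0|+|S_1|}\det\bar U_{S_0\cup S_1}.$$

**Step 3: Non-vanishing.** In the second factor, the coefficient of $X^{dkp}$ is, up to sign, the determinant of $\mathsf R^*\gamma^*$ on $\mathcal P_{kp-1}$ modulo $Y^k$. It is nonzero by Lemmas 3.2.1 and 3.2.3.

Thus $Q_k\ne0$. Its order of vanishing $n_k^-$ at $X=0$ and its degree $n_k^+$ satisfy the stated inequalities, and they count the slopes as claimed. The Newton polygon contains the segment joining the two points $(n_k^\pm,\ H(n_k^\pm)v(w))$, and $H$ is linear between $n_k^-$ and $n_k^+$. This gives the last assertion. ∎

### 3.4. Decomposition of the spectral variety

Let $\mathcal Z\subset\mathcal W\times\mathbb G_m$ be the hypersurface $P=0$. Over $\mathcal W^\alpha$, define $\mathrm{sl}$ on $\mathcal Z$ as in §1.2, with $X^{-1}$ in place of $U$.

**Proposition 3.4.1.**

1. *For $J=\{k\}$ or $J=(k,k+1)$, the locus $\mathrm{sl}\in J$ is open and closed in $\mathcal Z|_{\mathcal W^\alpha}$. It is finite flat over $\mathcal W^\alpha$, of degree at most $dp$.*
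2. *Put $\delta=\eta/(dp^2+1)$ and $M=(p-1)\,(dp)!$. Over $\mathcal W^\alpha(\eta,\delta)$, each locus $\mathrm{sl}=s$ is open and closed, and finite flat. It is empty unless $s\in M^{-1}\mathbf Z$.*

*Proof.* For the first assertion, work over an affinoid in $\mathcal W^\alpha\cap\mathcal W_\omega$. By the maximum principle, the series (9) is power-bounded and congruent to $Q_k$ modulo topologically nilpotent elements.

Weierstrass preparation and Hensel's lemma now show that the loci $\mathrm{sl}<k$ and $\mathrm{sl}\le k$ are open and closed, and finite flat of degrees $n_k^-$ and $n_k^+$. Taking differences proves the assertion.

For the second assertion, put $C=dp^2$. On the interval $[dkp,\,d(k+1)p]$, the slopes of $H$ lie between $k(p-1)$ and $(k+1)(p-1)$. By Proposition 3.3.2 and convexity, the Newton polygon at $n$ has height at most $(H(n)+C)v(w)$.

Write $c_n=\sum_mb_{n,m}w^m$ with $b_{n,m}\in\mathbf Z_p[[Z_1]]$, and let $\kappa\in\mathcal W^\alpha(\eta,\delta)\cap\mathcal W_\omega$. If $b_{n,m}$ is not a unit, then (8) gives $v(b_{n,m}(\kappa))\ge\max(\eta,H(n)-m)$. Hence
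$$v\big(b_{n,m}(\kappa)w^m\big)\ \ge\ H(n)v(w)+\eta-v(w)\ >\ (H(n)+C)\,v(w).$$

Let $m(n)$ be the least $m$ for which $b_{n,m}$ is a unit, or $\infty$ if there is none. If $m(n)\le H(n)+C$, then $v(c_n(\kappa))=m(n)v(w)$. Otherwise the point $(n,v(c_n(\kappa)))$ lies strictly above the Newton polygon.

So the Newton polygon, divided by $v(w)$, is independent of $\kappa$ and has integral vertices. By the first assertion, its segments have length at most $dp$. Factoring $P$ at the vertices, as before, completes the proof. ∎

## 4. The Siegel eigenvariety

We first recall the global inputs. We then show that $\mathcal E^\alpha$ maps to the spectral variety of a single cofree pair.

### 4.1. Eigenvarieties and parabolic Hida theory

We use the following standard properties of overconvergent cohomology; see [Han, §§3–4] and [Urb, §§3–5].

- **(E1)** The map $(\mathrm{wt},U^{-1}):\mathcal E\to\mathcal W\times\mathbb G_m$ is finite. Each irreducible component of $\mathcal E$ has Zariski open image in $\mathcal W$. It contains a Zariski dense set of points of dominant algebraic weight $\lambda$ whose eigenvalues occur in $H^*(\mathrm{Sh},V_\lambda^\vee[1/p])$.
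- **(E2)** Locally on $\mathcal W$, the cohomology of bounded slope is computed by a perfect complex whose formation commutes with specialisation. Hida's idempotent $\lim_nU_P^{n!}$ cuts out the part on which $v(U_P)=0$.
- **(E3)** Let $\kappa=\lambda\epsilon$, with $\lambda$ dominant and $\epsilon$ of finite order. On the part where $v(U_j)<\langle\lambda,\alpha_j^\vee\rangle+1$ for every $j$, overconvergent cohomology agrees with classical cohomology of weight $\lambda$ and nebentypus $\epsilon$.

We also use the following form of Hida's control theorem; see [TU], [Em] and [CN, §2.2]. The superscript "ord" denotes the part on which $U_P$ is invertible. Put $t=t_1\cdots t_g$. It differs from $\tau$ by a central element of $L(\mathbf Q_p)$.

**Theorem 4.1.1.** *There are smooth $p$-power torsion representations $V^b$ of $L(\mathbf Q_p)$, for $b\geq 0$, which are admissible over $K$ and have the following property. For every dominant $\lambda$ there is a $U$-equivariant spectral sequence*
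$$H^a\big(I,\mathrm{Hom}(W_\lambda,V^b)\big)\Longrightarrow H^{a+b}\big(\mathrm{Sh},V_\lambda^\vee\otimes\mathbf Q_p/\mathbf Z_p\big)^{\mathrm{ord}}.$$
*On the left, $U$ is the operator of §2.3 for the pair $(V^b,\ \Phi=\mathsf st)$.*

We recall the construction in order to fix the normalisation. Take the cohomology with coefficients in $\mathbf Q_p/\mathbf Z_p$ at the infinite level $N_P(\mathbf Z_p)$, and invert $U_P$ to obtain $V^b$. The elements of $L(\mathbf Q_p)$ that conjugate $N_P(\mathbf Z_p)$ into itself act by conjugation followed by corestriction. Once $U_P$ is inverted, this action extends to $L(\mathbf Q_p)$. The modules $V^b$ are admissible because derived ordinary parts preserve admissibility.

On ordinary parts, independence of the level replaces $\mathrm{Iw}$ by $I\ltimes N_P(\mathbf Z_p)$, and independence of the weight replaces $V_\lambda^\vee$ by $W_\lambda^\vee$. The spectral sequence is then the Hochschild–Serre spectral sequence.

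### 4.2. The halo decomposition

Resolve each pair $V^b$ by cofree pairs $C^{0,b}\to C^{1,b}\to\cdots$. Let $P$ and $\mathcal Z$ be the Fredholm series and the spectral variety of the cofree pair
$$\bigoplus_{a+b\le g(g+1)}C^{a,b}.$$

**Proposition 4.2.1.** *The map $(\mathrm{wt},U^{-1})$ restricts to a finite map $\mathcal E^\alpha\to\mathcal Z$.*

*Proof.* Let $\lambda$ be dominant. Let $R_\lambda^{a,b}$ be the characteristic polynomial of $U$ on the lattice $\mathcal L_\lambda$ attached to $C^{a,b}$. By §2.3 and (4), the operator $R_\lambda^{a,b}(U)$ kills the term of bidegree $(a,b)$ in Theorem 4.1.1. Hence $\prod_{a+b=j}R_\lambda^{a,b}(U)$ kills the abutment in degree $j$.

Passing to rational Tate modules, the same operator kills $H^j(\mathrm{Sh},V_\lambda^\vee[1/p])^{\mathrm{ord}}$. By Lemma 3.3.1, every nonzero eigenvalue $u$ of $U$ on this space satisfies $P(\lambda,u^{-1})=0$.

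By (E1), the function $P(\mathrm{wt},U^{-1})$ therefore vanishes on a Zariski dense subset of the reduced space $\mathcal E^\alpha$. So it vanishes identically. Finiteness also follows from (E1). ∎

*Proof of Theorem 1.2.1 and of the first assertion of Theorem 1.2.2.* Pull back the decompositions of Proposition 3.4.1 along the finite map of Proposition 4.2.1. ∎

*Proof of Corollary 1.2.3.* Suppose that $\mathcal C$ lies over $\mathcal W_\omega$. By (E1), it meets some $\mathcal E_J$. The intersection has dimension $g+1$ and is finite over the irreducible space $\mathcal W^\alpha\cap\mathcal W_\omega$, so it maps onto that space.

Consider weights $\lambda\epsilon\in\mathcal W_\omega$ for which the conductor of $\epsilon\circ\alpha^\vee$ tends to infinity. Then $v(w)\to0$. Since $\mathrm{sl}$ is bounded on $\mathcal E_J$, we have $v(U)\to0$ at the points of $\mathcal C\cap\mathcal E_J$ above these weights. By (E3), these points are eventually classical. This proves the first assertion.

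Now suppose that $\mathcal C$ is finite over $\mathcal W_\omega$. The norm of $U$ is an invertible function on an open polydisc, so it has constant valuation. The component $\mathcal C$ meets only finitely many $\mathcal E_J$, so this valuation tends to $0$ with $v(w)$. It is therefore $0$. Since $v(U)\ge0$ everywhere, $v(U)=0$ on $\mathcal C$. ∎

### 4.3. Multiplicities and arithmetic progressions

*Proof of the second and third assertions of Theorem 1.2.2.* Take $\delta$ and $M$ as in Proposition 3.4.1.

**Step 1: Independence of the weight.** Over a connected affinoid in $\mathcal W$, consider the $U_P$-ordinary summand of the perfect complex in (E2). Form the alternating product of the polynomials $\det(1-XU)$ on its terms. This rational function commutes with specialisation. Over a field, it equals the corresponding alternating product on cohomology.

At the generic point, only components of full dimension contribute. By Proposition 4.2.1, their images are irreducible components $\mathcal Z'$ of $\mathcal Z$. Each occurs with an integer multiplicity $m(\mathcal Z')$. This is an alternating sum of generic ranks of coherent sheaves on $\mathcal Z'$, so it does not depend on the affinoid.

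The resulting identity between ratios of polynomials with constant term $1$ specialises to every weight. With the sign chosen as in the definition of $\mu_\kappa$, it gives
$$\mu_\kappa(s)=\sum_{\mathcal Z'}m(\mathcal Z')\,\deg\big(\mathcal Z'_\kappa\cap\{\mathrm{sl}=s\}\big).$$

Each $\mathcal Z'$ is a Fredholm hypersurface, and so it is flat over $\mathcal W$. By Proposition 3.4.1, its part with $\mathrm{sl}=s$ is finite flat over the connected space $\mathcal W^\alpha(\eta,\delta)\cap\mathcal W_\omega$. The degrees above are therefore constant on this space, and they vanish unless $s\in M^{-1}\mathbf Z_{\ge 0}$. This proves the second assertion.

**Step 2: A reflection formula.** Choose $n\ge1$ with $1/(p^{n-1}(p-1))<\delta$, and put $c=p^{n-1}$. Fix $\omega$ and $k\ge0$. Choose a dominant $\lambda$ with $\langle\lambda,\alpha^\vee\rangle=k$. Choose a finite order character $\epsilon$ such that

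- $\epsilon$ is trivial on $Z_1$;
- $\epsilon(\alpha^\vee(\exp p))$ has order $p^n$;
- $\lambda\epsilon\in\mathcal W_\omega$.

Let $s_\alpha$ be the reflection in $\alpha$. Both $\lambda\epsilon$ and $\lambda\cdot s_\alpha\epsilon$ lie in $\mathcal W^\alpha(\eta,\delta)$, and at both weights $\mathrm{sl}=c\cdot v(U)$. Since $\lambda-s_\alpha\lambda=k\alpha$, the second weight lies in the component indexed by $s_\alpha(\omega)\bar\alpha^k$. By (E3), the $U_P$-ordinary cohomology with $0<\mathrm{sl}<(k+1)c$ is classical at both weights.

Let $\pi^j$ be the smooth admissible representation of $G(\mathbf Q_p)$ on the classical cohomology of degree $j$ and weight $\lambda$. Finite-slope eigenvalues correspond, with multiplicities, to the characters $\psi$ in the normalised Jacquet module of $\pi^j$. Let $\rho$ be half the sum of the positive roots. For a dominant cocharacter $\nu$, the normalised eigenvalue of $\nu(p)$ has valuation
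$$\mathrm{val}_\psi(\nu)=\langle\lambda+\rho,\nu\rangle+v\big(\psi(\nu(p))\big).$$
We extend $\mathrm{val}_\psi$ linearly to all cocharacters.

For the characters under consideration, $\psi\circ\alpha^\vee$ is ramified. The principal series of $L(\mathbf Q_p)$ induced from $\psi$ is then irreducible, with Jacquet module $\psi\oplus s_\alpha\psi$. By transitivity of the Jacquet functor, $\psi$ and $s_\alpha\psi$ occur in the Jacquet module of $\pi^j$ with the same multiplicity.

The centre of $G$ acts with unit normalised eigenvalues. So the condition $v(U_P)=0$ says exactly that $\mathrm{val}_\psi$ vanishes on the central cocharacters of $L$. This condition is invariant under $\psi\mapsto s_\alpha\psi$.

Assume it, and write $t=\nu(p)$. Then $\nu+s_\alpha\nu$ is central in $L$, and $\nu-s_\alpha\nu=\alpha^\vee$. Hence
$$\mathrm{val}_\psi(\nu)+\mathrm{val}_{s_\alpha\psi}(\nu)=\mathrm{val}_\psi(\nu+s_\alpha\nu)+\langle\lambda+\rho,\alpha^\vee\rangle=k+1.$$
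Taking Euler characteristics and using Step 1, we obtain
$$\mu_\omega(s)=\mu_{s_\alpha(\omega)\bar\alpha^k}\big((k+1)c-s\big)\qquad\text{for }0<s<(k+1)c.\tag{10}$$

**Step 3: Periodicity.** Given $s>0$, choose $k$ with $s<(k+1)c$. Apply (10) to the triple $(\omega,k,s)$ and to the triple $(\omega\bar\alpha,k+1,s+c)$. The two right-hand sides agree, because $s_\alpha(\bar\alpha)=\bar\alpha^{-1}$. Hence $\mu_{\omega\bar\alpha}(s+c)=\mu_\omega(s)$.

Since $\bar\alpha^{p-1}=1$, the function $\mu_\omega$ has period $(p-1)c$ on $s>0$. Its support lies in $M^{-1}\mathbf Z$, which gives the final statement of the theorem. ∎
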